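\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}

\def\a{\alpha}
\def\e{\varepsilon}
\def\f{\varphi}
\def\s{\sigma}
\def\o{\omega}
\def\Om{\Omega}
\def\D{\Delta}
\def\E{{\bf E}}
\def\Pr{{\bf P}}
\def\F{{\bf F}}
\def\FF{\mathcal{F}}
\def\PP{\mathcal{P}}
\def\Sym{{\rm Sym}}
\def\Alt{{\rm Alt}}
\def\fix{{\rm fix}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{dfn}[lem]{Definition}

\title{Multiple transitivity in groups and schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a $t$-transitive permutation group of degree $n$ that does not
contain the alternating group. Without using the classification of finite
simple groups, we prove that $t\le(3+o(1))\log n/\log\log n$. This improves
the order of magnitude of the bound $t<3\log n$, obtained by Wielandt in 1934.
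We prove the same estimate for combinatorial schemes of sufficiently large
arity, which are not assumed to have any automorphisms.
\end{abstract}

\section{Introduction}\label{sc_intro}

Let $\Om$ be a set of $n$ points and let $G\le\Sym(\Om)$. The degree of
transitivity of $G$ is the largest $t$ such that $G$ is transitive on the
ordered $t$-tuples of distinct points. We call $G$ a giant if it contains
$\Alt(\Om)$, and we ask how large $t$ can be when $G$ is not a giant.

We treat this question for groups, where the problem is to answer it without
the classification of finite simple groups, and for schemes, where no group is
given to which the classification could be applied.

\subsection{Two ways to measure transitivity}

Write $\Om^{(j)}$ for the set of $j$-tuples of distinct points. We refer to $j$
as the level. Let $\fix(g)$ be the number of fixed points of $g$ and put
$(x)_j=x(x-1)\cdots(x-j+1)$. The character of $G$ on $L^2(\Om^{(j)})$ is
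$\chi_j(g)=(\fix(g))_j$. Its average
\[
\chi_j(G)=\frac1{|G|}\sum_{g\in G}\chi_j(g)
\]
is the trace of the projection onto the invariant functions, so it is the
number of orbits at level $j$. This is our first measure.

For the second, choose uniformly at random a $j$-element set $A\subset\Om$ and
two distinct points $y,z\notin A$. We say that $A$ separates $y$ from $z$ if no
element of $G$ fixes $A$ pointwise and maps $y$ to $z$. Put
\[
q_j=\Pr(A\text{ does not separate $y$ from $z$}).
\]
If $G$ is $t$-transitive, then $\chi_j(G)=1$ for $j\le t$ and $q_j=1$ for $j<t$.
Our arguments concern the way these quantities move away from $1$ at the
subsequent levels.

\subsection{Prior results}

Suppose that $G$ is $t$-transitive and not a giant. The problem of bounding $t$
goes back to Jordan and Bochert. A short proof of $t\le C\log^2n/\log\log n$ was
given by Babai and Seress \cite{BS}. Wielandt \cite{Wi1} proved in 1934 that
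\begin{equation}\label{eq_Wie}
t<3\log n;
\end{equation}
see \cite[Section 5.5]{DM} for an exposition. To our knowledge, the order of
magnitude in (\ref{eq_Wie}) has not been improved since by any argument that is
independent of the classification.

With the classification one has $t\le5$; see \cite{Cam}, and \cite{Har} for a
recent account of its role in permutation group theory. Wielandt \cite{Wi2} had
earlier deduced $t\le7$ from Schreier's conjecture, but the only known proof of
that conjecture also uses the classification.

The proof of (\ref{eq_Wie}) starts from the symmetric group that $G$ induces on
a set of $t$ points. If $n$ is small, one finds an element above this group that
fixes most of $\Om$, and this contradicts the classical lower bounds for the
minimal degree. We keep this outline, but we need a new argument for each of its
two halves. The element we construct is only known to have $n^{1-o(1)}$ fixed
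points, and the classical bounds do not forbid this.

\subsection{The role of multiplicities}

A preliminary step (Lemma \ref{lm_polylog}) adapts the method by which Varj\'u \cite{Var} estimates spectral
gaps in compact groups. He works along a tower of quotients and uses two facts.
First, a pointwise inequality between characters shows that the trace of an
averaging operator grows at most by the index when one passes to a higher level.
Second, a group acts on each eigenspace, so a bound on the trace leaves no room
for large eigenvalues in representations of large dimension. The second fact
was used earlier by Sarnak and Xue \cite{SX} and by Gowers \cite{Gow}; see
\cite{Sab} for recent developments.

In that step we apply this to the tower $\Om^{(1)},\Om^{(2)},\ldots$ For $j\ge t$ we have
$\chi_j\le n^{j-t}\chi_t$ pointwise, so a $t$-transitive group satisfies
\begin{equation}\label{eq_index}
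\chi_j(G)\le n^{j-t}.
\end{equation}
The multiplicities are supplied by $\Sym(j)$, which permutes the coordinates and
commutes with $G$. This group is not quasirandom, as it has representations of
very small dimension. However, in every representation of dimension at most
$j^{j/3}$, the $3$-cycles have a large positive trace. We use this in the
following form.

\begin{lem}\label{lm_mult}
Let $j$ be sufficiently large and let $Y\le\Sym(j)$ have index at most
$j^{j/3}$. Then there is a set $B$ with $|B|\ge j^{2/3}/2$ such that $Y$
contains the group $\Alt(B)$ of even permutations supported on $B$.
\end{lem}

Statements of this kind go back to Bochert. What matters for us is that the
index may be as large as $j^{cj}$, and not only $e^{cj}$. This is the source of
the factor $\log\log n$ that we gain.

\subsection{Results about permutation groups}

\begin{thm}\label{th_group}
There is an absolute constant $c>0$ with the following property. If
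$G\le\Sym(\Om)$ is not a giant and its degree of transitivity is $t\ge2$, then
\[
n\ge\left(\frac{c\,t^{1/3}}{\log t}\right)^{t-1}.
\]
Consequently, as $n\to\infty$,
\[
t\le(3+o(1))\frac{\log n}{\log\log n}.
\]
\end{thm}

The content of the theorem is that it is proved without the classification. We
use no deep result on finite groups at all. We do not reach a bound independent
of $n$, and a classification-free proof of such a bound remains an open problem.

The theorem comes from comparing two estimates for fixed points. According to
the first, high transitivity forces a power saving.

\begin{prp}\label{pr_upper}
Suppose that $G$ is not a giant and that its degree of transitivity $t$ is
sufficiently large. Then every $1\ne g\in G$ satisfies
\[
\fix(g)\le n^{1-\delta},\qquad\text{where}\quad\delta=\tfrac1{18}\,n^{-1/(t-1)}.
\]
\end{prp}

The second produces an element with many fixed points. It does not require
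transitivity.

\begin{prp}\label{pr_lower}
Let $t$ be sufficiently large, let $L$ be a finite group and let
$\pi:L\to\Sym(t)$ be a surjective homomorphism. Suppose that $L$ acts on a
non-empty set of $n\le t^{t/3}$ points. Then for every $2\le R\le t^{1/3}$ there
is $g\in L$ with $\pi(g)\neq1$ and
\[
\fix(g)\ge n\exp\left(-C\Big(R+\frac{\log n}{R}\Big)\log t\right),
\]
where $C$ is an absolute constant.
\end{prp}

\subsection{Results about schemes}

The following notion of Ivanyos, Karpinski and Saxena \cite{IKS} retains the
counting properties of the orbits of a group.

\begin{dfn}\label{df_scheme}
Let $m\le n$. An $m$-scheme on $\Om$ consists of a partition $\PP_j$ of
$\Om^{(j)}$ for each $1\le j\le m$, such that
\begin{itemize}
\item[(i)] each permutation of the coordinates permutes the classes of $\PP_j$;
\item[(ii)] for $j\ge2$, deleting the last coordinate maps each class of $\PP_j$
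onto a class of $\PP_{j-1}$, and the fibres of this map have equal size.
\end{itemize}
The scheme is $t$-transitive if $\PP_t$ has only one class.
\end{dfn}

We show that in a highly transitive scheme, this numerical regularity is always
caused by a group.

\begin{thm}\label{th_scheme}
Let $t\ge2$ and $4t\,n^{3/(t-1)}\le m\le n$. Suppose that an $m$-scheme on $\Om$
is $t$-transitive but not $(t+1)$-transitive. Then the group of permutations
that preserve each class of $\PP_{t+1}$ is $t$-transitive.
\end{thm}

If one allows the classification, it follows that $t\le5$ for such a scheme.
Theorem \ref{th_group} gives the following without it.

\begin{cor}\label{cr_scheme}
Let $\e>0$, let $n$ be sufficiently large in terms of $\e$, and let $k,m$ be
positive integers with $100(k+\log^2n)\le m\le n$. If an $m$-scheme on $n$
points is $t$-transitive for some $t\ge(3+\e)\log n/\log\log n$, then it is
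$k$-transitive.
\end{cor}

Section \ref{sc_group} contains the proofs of the results on groups, and Section
\ref{sc_scheme} those of the results on schemes. Two eigenvalue computations,
one of which proves Lemma \ref{lm_mult}, are postponed to Section
\ref{sc_tech}.

Logarithms are natural unless a base is shown. The symbols $c$ and $C$ stand for
positive absolute constants, not necessarily the same in different formulas.

\subsection{Motivation}

Elementary estimates for multiply transitive groups, such as those of Babai
\cite{Ba1} and Pyber \cite{Pyb}, are of interest partly because their proofs may
survive when symmetry is replaced by regularity. This is the situation in
isomorphism testing. There one meets relations whose arity $k$ grows with $n$,
and one needs to extract canonical structures of smaller arity. Babai's Design
Lemma \cite{Ba2} reduces to arity two after naming up to $k-1$ points.

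Corollary \ref{cr_scheme} gives a reduction in which no point is named. The
stable colouring of the $m$-dimensional Weisfeiler--Leman algorithm (see
\cite{CFI}) induces an $m$-scheme. Thus, if a $k$-ary relation is not invariant
under $\Sym(\Om)$ and $m$ is as in the corollary, the algorithm finds a
non-trivial canonical relation of arity at most $(3+o(1))\log n/\log\log n$,
whatever the value of $k$.

\section{Permutation groups}\label{sc_group}

Except in Section \ref{sc_lower}, $G\le\Sym(\Om)$ is not a giant and $t\ge2$ is
its degree of transitivity. An $(n-2)$-transitive group has index at most two in
$\Sym(\Om)$, so $t\le n-3$.

The plan is as follows. We first show by induction on the level that $q_j$
decays quickly for $j\ge t$. We then confront this with two lower bounds for
$q_j$. One comes from (\ref{eq_index}) and gives a preliminary estimate for $t$.
The other comes from an element with many fixed points and gives Proposition
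\ref{pr_upper}.

\subsection{Induction on the level}

A family of $j$-element subsets of a set $\D$ is a $\tau$-design if all
$\tau$-element subsets of $\D$ lie in the same number of its members. The
density of the family is its size divided by $\binom{|\D|}{j}$. The next lemma
is proved in Section \ref{sc_tech}.

\begin{lem}\label{lm_shadow}
Let $0\le\tau\le j<|\D|$ and let $\FF$ be a $\tau$-design of $j$-element sets of
density $\a>0$. Let $\a'$ be the density of the family of $(j+1)$-element sets
that contain a member of $\FF$. Then
\[
\frac{1-\a'}{\a'}\le\frac{j-\tau}{j+1}\cdot\frac{1-\a}{\a}.
\]
\end{lem}

\begin{lem}\label{lm_decay}
For $t\le J\le n-2$ we have
\begin{equation}\label{eq_decay}
q_J\le nt\binom{J}{t-1}^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Fix distinct points $y,z$ and put $\D=\Om\setminus\{y,z\}$. For $t\le j\le J$,
let $\FF_j$ be the family of $j$-element subsets of $\D$ that separate $y$ from
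$z$. We use only three properties of these families.
\begin{itemize}
\item[(a)] $\FF_j$ is a $(t-2)$-design of density $1-q_j$.
\item[(b)] For $j<J$, a $(j+1)$-element subset of $\D$ that contains a member of
$\FF_j$ belongs to $\FF_{j+1}$.
\item[(c)] $1-q_t\ge1/n$.
\end{itemize}
The stabilizer of $y$ and $z$ preserves $\FF_j$ and is $(t-2)$-transitive on
$\D$. The density of $\FF_j$ does not depend on $y,z$, as $G$ is $2$-transitive.
This proves (a), and (b) is clear. Since $G$ is $t$-transitive but not
$(t+1)$-transitive, the stabilizer of any $t$ points has at least two orbits on
the other $n-t$ points. The proportion of ordered pairs of distinct points that
lie in different orbits is then at least $2/(n-t)$, which gives (c).

By (a), (b) and Lemma \ref{lm_shadow},
\[
\frac{q_{j+1}}{1-q_{j+1}}\le\frac{j-t+2}{j+1}\cdot\frac{q_j}{1-q_j}.
\]
Starting from (c), we obtain
\[
q_J\le n\prod_{j=t}^{J-1}\frac{j-t+2}{j+1}
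=n\,\frac{t!\,(J-t+1)!}{J!}=nt\binom{J}{t-1}^{-1}.\qedhere
\]
\end{proof}

\subsection{A poly-logarithmic bound}

The following lemma is weaker than (\ref{eq_Wie}). We prove it because it shows
the comparison of traces and multiplicities in its simplest form, and because it
makes the paper independent of \cite{Wi1}.

\begin{lem}\label{lm_polylog}
If $t$ is sufficiently large, then $t\le\log^2n$.
\end{lem}

\begin{proof}
Suppose that $\log^2n<t$. Put
\[
s=\lceil5\log_2n\rceil,\qquad j=\min\{n,\,t+s+3\}.
\]
As $t$ is large, $s+2\le t$, and (\ref{eq_index}) gives
\[
\chi_j(G)\le n^{s+3}\le e^{8\log^2n}\le e^{8t}\le j^{j/3}.
\]
The group $\Sym(j)$ permutes the $\chi_j(G)$ orbits of $G$ on $\Om^{(j)}$. The
stabilizer of the orbit of a tuple is identified with the group that $G$ induces
on the set of its entries. By Lemma \ref{lm_mult}, $G$ induces at least one
$3$-cycle on every $j$-element set.

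If $j=n$, then $G$ contains a $3$-cycle. Being $3$-transitive, it contains all
of them and is a giant. Hence $j=t+s+3$. Choose at random a $j$-element set $U$
and distinct points $y,z,w\in U$. With probability at least $j^{-3}$, some
element of $G$ acts on $U$ as the cycle $(y\,z\,w)$, and then
$U\setminus\{y,z,w\}$ does not separate $y$ from $z$. Thus $q_{t+s}\ge n^{-3}$.
However,
\[
\binom{t+s}{t-1}=\binom{t+s}{s+1}\ge\Big(\frac{t+s}{s+1}\Big)^{s+1}
\ge2^{s+1}\ge2n^5,
\]
so (\ref{eq_decay}) gives $q_{t+s}\le n^{-3}/2$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{pr_upper}}

The idea is that the fixed sets of two random conjugates of $g$ intersect almost
exactly as independent random sets do, except with probability $n^{-ct}$. If
they are large, they therefore cover a good proportion of the $J$-element sets,
even for $J$ well beyond $t$.

Put $J=\lceil2t\,n^{1/(t-1)}\rceil$. By Lemma \ref{lm_polylog}, for large $t$ we
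have
\begin{equation}\label{eq_J}
t\le J\le3t\,n^{1/(t-1)}\le n^{1/20}.
\end{equation}
Since $\binom{J}{t-1}\ge(J/(t-1))^{t-1}\ge2^{t-1}n$, Lemma \ref{lm_decay} gives
\begin{equation}\label{eq_qsmall}
q_J\le t\,2^{1-t}<1/12.
\end{equation}

Let $1\ne g\in G$, let $F$ be its set of fixed points and put $\f=|F|$. As
$\delta<1/10$, we may assume that $\f\ge n^{9/10}$. Choose $y$ with
$z:=g(y)\ne y$, and put $\D=\Om\setminus\{y,z\}$ and $N=n-2$. Then $F\subset\D$.
Let $K$ be the stabilizer of $y$ and $z$. For $h\in K$, the element $hgh^{-1}$
maps $y$ to $z$ and fixes $hF$ pointwise. Hence no subset of $hF$ separates $y$
from $z$.

Let $h$ be uniformly distributed in $K$ and put $X=|F\cap hF|$. For a
$J$-element set $A\subset\D$ put $Z(A)=\Pr(A\subset hF)$. Averaging over $A$, we
have
\[
\E Z=\frac{(\f)_J}{(N)_J},\qquad \E Z^2=\frac{\E\,(X)_J}{(N)_J}.
\]
Write $\xi=\f^2/N\ge n^{4/5}$. By (\ref{eq_J}), $(\f)_J\ge\f^J/2$. The
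Cauchy--Schwarz inequality now yields
\begin{equation}\label{eq_second}
q_J\ge\Pr(Z>0)\ge\frac{(\f)_J^2}{(N)_J\,\E\,(X)_J}\ge\frac{\xi^J}{4\,\E X^J}.
\end{equation}

We estimate $\E X^J$. Let $X_0$ be defined like $X$, but with $h$ uniform in
$\Sym(\D)$. This is a hypergeometric variable with mean $\xi$. Hoeffding's
inequality for sampling without replacement \cite[Theorems 1 and 4]{Hoe} states
that $\Pr(|X_0-\xi|\ge x)\le2\exp(-2x^2/\f)$ for $x>0$. By integration,
\[
\E(X_0-\xi)^{2a}\le2\,a!\,(\f/2)^a\le(an)^a
\]
for all integers $a\ge1$. Since $K$ is $(t-2)$-transitive on $\D$, the variables
$X$ and $X_0$ have the same moments up to order $t-2$. We take
$a=\lfloor t/2\rfloor-1$ and use Markov's inequality and (\ref{eq_J}). For large
$t$ we get
\[
\Pr(X>\xi+n^{7/10})\le(an^{-2/5})^a\le n^{-7a/20}\le n^{-t/6}.
\]
Outside this event, $X^J\le\xi^J(1+n^{-1/10})^J\le2\xi^J$. Moreover, we always
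have $X\le\f\le\xi n/\f$. Therefore
\[
\E X^J\le\xi^J\left(2+n^{-t/6}(n/\f)^J\right).
\]

If $(n/\f)^J\le n^{t/6}$, then (\ref{eq_second}) gives $q_J\ge1/12$, contrary to
(\ref{eq_qsmall}). Thus $n/\f>n^{t/(6J)}\ge n^{\delta}$ by (\ref{eq_J}), and the
proposition is proved.

\subsection{Proof of Proposition \ref{pr_lower}}\label{sc_lower}

We will lift a cycle of prime length $r$, where $r$ is about $R$. Lemma
\ref{lm_mult} provides many such cycles in the image of each point stabilizer.
The number of fixed points of a lift is controlled by certain small modules, and
a second multiplicity argument shows that one of the cycles acts almost
trivially on them.

We begin with Wielandt's reduction. Replace $L$ by a minimal subgroup that is
mapped onto $\Sym(t)$, and let $\Phi$ be the kernel of $\pi$ on it. If $S$ is a
Sylow subgroup of $\Phi$, then $L=\Phi N_L(S)$ by the Frattini argument, so
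$N_L(S)=L$ by minimality. Hence $\Phi$ is nilpotent.

Next we choose $r$. Below, $O$ runs through the orbits of $\Phi$, and $|O|_r$
denotes the largest power of $r$ dividing $|O|$. Let $\nu$ be the number of
primes in $(R,2R]$. They are all odd, and $\nu\ge cR/\log t$ by Chebyshev's
estimate. Since $\sum_r\log|O|_r\le\log n$ for every $O$, one of these primes
satisfies
\[
\sum_O\frac{|O|}{n}\log|O|_r\le\frac{\log n}{\nu}.
\]
We fix this $r$. By Jensen's inequality,
\begin{equation}\label{eq_prime}
\sum_O\frac{|O|}{|O|_r}\ge n^{1-1/\nu}.
\end{equation}
Write $\Phi=P\times Q$, where $P$ is an $r$-group and $r\nmid|Q|$. Both factors
are normal in $L$.

Let $\s\in\Sym(t)$ be an $r$-cycle and let $x\in L$ be an element of $r$-power
order with $\pi(x)=\s$. Define
\[
M(\s,O)=\frac1{|P|}\sum_{v\in P}|\{\o\in O:xv\o=\o\}|.
\]
This does not depend on the choice of $x$. Indeed, $\langle x\rangle P$ is a
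Sylow $r$-subgroup of $\pi^{-1}(\langle\s\rangle)=Q\langle x\rangle P$, and $xP$
is the set of its elements above $\s$. So the possible cosets $xP$ are conjugate
under $Q$, which preserves $O$.

\begin{lem}\label{lm_orbit}
For every orbit $O$ there is an $r$-cycle $\s$ such that
\[
M(\s,O)\ge\frac{|O|}{|O|_r}\,n^{-32(\log t)/R}.
\]
\end{lem}

\begin{proof}
Fix $\o\in O$, and denote stabilizers by a subscript. As $P$ and $Q$ have
coprime orders, $\Phi_\o=P_\o\times Q_\o$. Thus $[Q:Q_\o]=|O|/|O|_r$, and
distinct points of $Q\o$ lie in distinct $P$-orbits.

The group $Y=\pi(L_\o)$ has index at most $[L:L_\o]\le n\le t^{t/3}$ in
$\Sym(t)$. By Lemma \ref{lm_mult} it contains $\Alt(B)$ with $|B|\ge t^{2/3}/2$.
Choose disjoint $r$-cycles $\s_1,\ldots,\s_u$ supported on $B$, where
\[
u=\lfloor|B|/r\rfloor\ge\frac{t^{2/3}}{8R}\ge\frac R8.
\]

Multiply the terms of the upper central series of $Q$ by $Q_\o$, and refine the
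resulting abelian factors by characteristic subgroups. This gives a series
\[
Q_\o=Q_0\lhd Q_1\lhd\cdots\lhd Q_l=Q
\]
of $L_\o$-invariant subgroups with elementary abelian factors $V_i=Q_i/Q_{i-1}$.
The group $\Phi_\o$ acts trivially on $V_i$, because $P_\o$ centralizes $Q$ and
$Q_\o\le Q_{i-1}$. Hence $V_i$ is a representation of $Y$ over $\F_p$ for some
prime $p\ne r$. Note that
\[
\prod_i|V_i|=\frac{|O|}{|O|_r}\le n,\qquad\dim V_i\le\log_2n\le t^2.
\]

Let $V$ be one of these factors. Over the algebraic closure of $\F_p$, it is a
direct sum of one-dimensional characters of $\langle\s_1,\ldots,\s_u\rangle$.
Suppose that one of these characters is non-trivial on exactly $w\ge1$ of the
$\s_k$. For any even number of the cycles, there is an element of $\Alt(B)$ that
inverts them by conjugation and centralizes the others. Since $r$ is odd, these
elements carry our character to at least $2^{w-1}$ different characters, and all
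of them occur in $V$. Therefore $2^{w-1}\le t^2$, and $w\le4\log t$. Writing
$C_V(\s_k)$ for the space of fixed vectors, we conclude that
\[
\sum_{k=1}^u\big(\dim V-\dim C_V(\s_k)\big)\le4\log t\cdot\dim V.
\]
It follows that $\prod_k\prod_i[V_i:C_{V_i}(\s_k)]\le n^{4\log t}$. So one of the
cycles $\s=\s_k$ satisfies
\begin{equation}\label{eq_module}
\prod_i|C_{V_i}(\s)|\ge\frac{|O|}{|O|_r}\,n^{-32(\log t)/R}.
\end{equation}

Since $\s\in Y$, we can compute $M(\s,O)$ using an element $x\in L_\o$, namely
the $r$-part of any preimage of $\s$ in $L_\o$. If a $P$-orbit $O'\subset O$ is
invariant under $x$, then each of its points is fixed by $xv$ for a proportion
$1/|O'|$ of the elements $v\in P$. Such an orbit thus contributes $1$ to
$M(\s,O)$. The points of $C_Q(x)\o$ are fixed by $x$ and lie in distinct
$P$-orbits, so
\[
M(\s,O)\ge[C_Q(x):C_{Q_\o}(x)]=\prod_i[C_{Q_i}(x):C_{Q_{i-1}}(x)].
\]
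When a cyclic group acts on a finite group of coprime order, every fixed element
of a quotient by an invariant normal subgroup is the image of a fixed element
\cite[Corollary 3.28]{Isa}. Hence the $i$th factor above equals $|C_{V_i}(\s)|$,
and (\ref{eq_module}) proves the lemma.
\end{proof}

We sum over $O$ and use (\ref{eq_prime}). As there are at most $t^{2R}$ cycles of
length $r$, one of them satisfies
\[
\sum_OM(\s,O)\ge t^{-2R}\,n^{1-1/\nu-32(\log t)/R}.
\]
The left hand side is the average of $\fix(g)$ over a coset $xP$, all of whose
elements are mapped to $\s\ne1$. Since $1/\nu\le C(\log t)/R$, one of these
elements has the property required in the proposition.

\subsection{Proof of Theorem \ref{th_group}}

By decreasing $c$, we may assume that $t$ is large. We may also assume that
$n\le t^{t/3}$. Put
\[
R=\min\{\log n,\,t\}^{1/3}.
\]
Then $R\le(\log n)/R$, and $R\ge t^{1/6}$ by Lemma \ref{lm_polylog}.

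The setwise stabilizer in $G$ of a $t$-element set maps onto $\Sym(t)$.
Proposition \ref{pr_lower}, applied to its action on $\Om$, gives $1\neq g\in G$
with
\[
\fix(g)\ge n^{1-C(\log t)/R}.
\]
Comparing this with Proposition \ref{pr_upper}, we find that
\begin{equation}\label{eq_final}
n^{1/(t-1)}\ge\frac{cR}{\log t}.
\end{equation}
The right hand side exceeds $e^2$ for large $t$, so $\log n\ge2(t-1)\ge t$.
Therefore $R=t^{1/3}$, and (\ref{eq_final}) is the first claim.

For the second claim we may assume that $t\ge\log n/\log\log n$. Then
$t\to\infty$ and $\log t\ge(1-o(1))\log\log n$, whence
\[
\log n\ge(1/3-o(1))\,t\log t\ge(1/3-o(1))\,t\log\log n.
\]

\subsection{Some remarks about the limits of the method}

The constant $3$ is probably not the best that these ideas can give, but a
smaller order of magnitude would require a substitute for Proposition
\ref{pr_lower}. That statement fails for $n=t!$, as the regular action of
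$\Sym(t)$ shows.

It is also essential that the transitivity is exact. The group
${\rm GL}_d(\F_2)$ acts on $n=2^d-1$ vectors, and a single orbit contains all but
a proportion $O(n^{-1/2})$ of the $\lfloor d/2\rfloor$-tuples. So no argument
that tolerates an error of this size can give $t=o(\log n)$.

\section{Schemes}\label{sc_scheme}

We write $x\approx x'$ if two tuples lie in the same class. By Definition
\ref{df_scheme}, selecting some of the coordinates, in any order, maps a class
onto a class with fibres of equal size. We use this fact repeatedly.

\begin{proof}[Proof of Theorem \ref{th_scheme}]
Put $J=\lceil2t\,n^{3/(t-1)}\rceil$, so that $J+t+1\le m$. Let $A$ be the set of
entries of a tuple $a$, and let $y,z\notin A$. We now say that $A$ separates $y$
from $z$ if $(a,y)\not\approx(a,z)$. This does not depend on the order of the
entries. We define $q_j$ and $\FF_j$ as before, and we check properties (a)--(c)
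from the proof of Lemma \ref{lm_decay}.

For $t\le j\le J$, the set of $(y,z,a)\in\Om^{(j+2)}$ with
$(a,y)\not\approx(a,z)$ is a union of classes. As $\PP_t$ has one class, every
$t$-tuple is the initial segment of the same number of its elements. This gives
(a). Property (b) follows by deleting a coordinate. Finally, every $t$-tuple has
an extension in each class of $\PP_{t+1}$, and there are at least two classes.
This gives (c) in the same way as for groups.

Hence (\ref{eq_decay}) holds, and
\[
q_J\le\frac{nt}{2^{t-1}n^3}\le n^{-2}.
\]
There are fewer than $n^2$ pairs $y,z$, so there is $a\in\Om^{(J)}$ such that the
tuples $(a,y)\in\Om^{(J+1)}$ all lie in different classes.

We now construct automorphisms from $a$ by a standard argument; compare
\cite{EKP}. Let $a'\approx a$. The classes of $\PP_{J+1}$ above the class of $a$
have fibres of size one. So there is a unique permutation $g$ of $\Om$ such that
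$ga=a'$ and $(a',gy)\approx(a,y)$ for all $y$ outside $a$.

Let $w$ be a tuple of at most $t+1$ distinct points outside $a$. There is $w'$
with $(a',w')\approx(a,w)$. Considering one entry of $w$ at a time, we see that
any such $w'$ equals $gw$. Every $x\in\Om^{(t+1)}$ is a selection of coordinates
of some $(a,w)$, so $gx\approx x$. Thus $g$ preserves each class of $\PP_{t+1}$.

Given $x,x'\in\Om^{(t)}$, write $x$ as a selection of coordinates of some
$(a,w)$. Since $x\approx x'$, there is $(a',w')\approx(a,w)$ for which the same
selection gives $x'$. The permutation attached to this $a'$ maps $(a,w)$ to
$(a',w')$, hence it maps $x$ to $x'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr_scheme}]
Suppose that the scheme is not $k$-transitive. Increasing $t$, we may assume
that $t<k$ and that the scheme is $t$-transitive but not $(t+1)$-transitive. For
large $n$ we have $t-1\ge3\log n/\log\log n$, so $n^{3/(t-1)}\le\log n$. If
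$t\le1+\log n$, it follows that $4t\,n^{3/(t-1)}\le8\log^2n$. Otherwise
$4t\,n^{3/(t-1)}\le4e^3k$. In both cases Theorem \ref{th_scheme} applies.

The group it provides has degree of transitivity exactly $t$, since it preserves
the classes of $\PP_{t+1}$. It is not a giant, since $t+1\le k\le n-2$. This
contradicts Theorem \ref{th_group}.
\end{proof}

\section{Some technicalities}\label{sc_tech}

\begin{proof}[Proof of Lemma \ref{lm_mult}]
Let $T$ be the sum of all $3$-cycles in the group algebra of $\Sym(j)$. Consider
the irreducible representation attached to a partition $\lambda$ of $j$, and let
$d_\lambda$ be its dimension. For a box $b$ of $\lambda$, let $h(b)$ be its hook
length and $\kappa(b)$ its content, that is, its column number minus its row
number. We need three classical facts:
\[
\prod_bh(b)=\frac{j!}{d_\lambda},\qquad
\sum_bh(b)^2=j^2+\sum_b\kappa(b)^2,
\]
and $T$ acts by the scalar
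\[
\theta_\lambda=\sum_b\kappa(b)^2-\binom j2.
\]
The first is the hook length formula and the second is
\cite[I.1, Example 5]{Mac}. The third is due to Frobenius. It follows from the
identity $\sum_iX_i^2=T+\binom j2$ for the Jucys--Murphy elements
$X_i=\sum_{a<i}(a\,i)$, whose joint eigenvalues are the contents.

Suppose that $d_\lambda\le j^{j/3}$. Since $j!\ge(j/e)^j$, the geometric mean of
the hook lengths is at least $j^{2/3}/e$. The inequality of arithmetic and
geometric means gives, for large $j$,
\[
\theta_\lambda\ge e^{-2}j^{7/3}-\tfrac32j^2\ge j^{7/3}/8.
\]

This applies to every irreducible constituent of $L^2(\Sym(j)/Y)$, because the
whole space has dimension at most $j^{j/3}$. The trace of $T$ on this space is
its dimension times the number of $3$-cycles in $Y$. Hence $Y$ contains at least
$j^{7/3}/8$ of them.

The supports of these $3$-cycles form a hypergraph. If $B_1,B_2,\ldots$ are its
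non-trivial connected components, the $3$-cycles generate $\prod_i\Alt(B_i)$.
Therefore
\[
\frac{j^{7/3}}8\le\sum_i\frac{|B_i|^3}3\le\frac j3\max_i|B_i|^2,
\]
and the largest component has at least $j^{2/3}/2$ points.
\end{proof}

The last proof combines the eigenvalues of the Johnson scheme (see \cite{Del})
with Tanner's argument for vertex expansion \cite{Tan}.

\begin{proof}[Proof of Lemma \ref{lm_shadow}]
Put $N=|\D|$, and let $H_i$ be the space of real functions on the $i$-element
subsets of $\D$, with the counting inner product. Define $U:H_i\to H_{i+1}$ by
$Uf(B)=\sum_{A\subset B}f(A)$, and let $D$ be its adjoint, with $D=0$ on $H_0$.
Direct counting shows that $DU-UD$ is multiplication by $N-2i$ on $H_i$.

Since $H_i=(H_i\cap\ker D)\oplus UH_{i-1}$, the space $H_j$ is spanned by the
subspaces $W_i=U^{j-i}(H_i\cap\ker D)$ for $0\le i\le j$. By the commutation
relation, the selfadjoint operator $DU$ acts on $W_i$ by the scalar
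\[
\sum_{l=i}^j(N-2l)=(j+1-i)(N-j-i).
\]
For $i>\tau$ this is at most $(j-\tau)(N-j)$.

Let $f=1_\FF-\a$. As $\FF$ is a $\tau$-design, $D^{j-\tau}f$ is constant, and it
vanishes because $f$ has mean zero. So $f$ is orthogonal to $W_i$ for all
$i\le\tau$, and
\[
\|Uf\|^2\le(j-\tau)(N-j)\|f\|^2.
\]
The function $\psi=U1_\FF/(j+1)=\a+Uf/(j+1)$ has mean $\a$, and its support has
density $\a'$. Using $\binom N{j+1}=\frac{N-j}{j+1}\binom Nj$ to pass from sums
to averages, we obtain
\[
\a^2\le\a'\,\E\psi^2\le\a'\left(\a^2+\frac{j-\tau}{j+1}\,\a(1-\a)\right).
\]
Dividing by $\a'\a^2$ gives the claim.
\end{proof}

\end{document}
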